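\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\sect}[1]{\bigskip\centerline{\sc #1}\bigskip}
\newcommand{\hd}[1]{\medskip\par\noindent{\bf #1}\ }
\newcommand{\pf}[1]{\medskip\par\noindent{\em #1:}\ }

\title{Lower bounds for solutions of the Schr\"odinger equation.\\
Where can a free particle hide?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The free Schr\"odinger equation in $\R^d$ is observable from a set $U$ if every solution leaves in $U$, during a given time $T$, a fixed portion of its mass. When $d\ge2$ and there are straight lines that miss $U$, this was known for periodic sets and for some of their relatives. We prove it for every set which contains a ball of a fixed radius inside each unit ball, in all dimensions and for all $T$. The constant is $e^{C/T}$ for small $T$. This order is optimal, and appears to be new even on tori.

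For measurable thick sets we obtain the same estimate with a loss that is polynomial in the frequency. It follows that the energy of the damped Klein--Gordon equation decays polynomially if and only if the damping is thick.

The proofs apply a pointwise norm similar to Bang's and a Remez inequality of Nazarov--Sodin--Volberg type to wave packets continued to imaginary time.
\end{abstract}

\sect{\S1. Motivation and main results}

Let $f\in L^2(\R^d)$, and let its Fourier transform vanish outside the ball of radius $\Lambda\ge2$. Then $\Lambda$ plays the part of a degree, and $f$ cannot be too small on a set that is well spread. We shall need two meanings of the last words.

\hd{Definition.} A Borel set $U\subset\R^d$ is {\em $(\gamma,L)$-thick} if it occupies at least the fraction $\gamma>0$ of every ball of radius $L$. It is {\em $(r,L)$-equidistributed} if every ball of radius $L$ contains a ball of radius $r>0$ lying in $U$. We omit the parameters when their values do not matter.

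\medskip
By the Logvinenko--Sereda theorem in the form of Kovrijkine \cite{Kov}, for $(\gamma,1)$-thick $U$,
\[
\|f\|^2\le (2/\gamma)^{C\Lambda}\int_U|f|^2 . \tag{1.1}
\]
Here $\|\cdot\|$ is the norm in $L^2(\R^d)$. In \S\S1--4, the positive constants $C,c$ depend only on $d$. The exponential growth in $\Lambda$ cannot be avoided, even for equidistributed sets.

Now set $f$ in motion: let $u(t)=e^{it\Delta}f$. The Schr\"odinger equation is {\em observable from $U$ in time $T$} if
\[
\|f\|^2\le C_T\int_0^T\!\!\int_U|u(t,x)|^2\,dx\,dt,\qquad f\in L^2(\R^d). \tag{1.2}
\]
By duality, this is the same as exact controllability from $U$. The problem is to describe the sets for which (1.2) holds.

Thickness is necessary \cite{MPS}, and on the line it is also sufficient \cite{HWW,MPS,SSY}. For $d\ge2$, the classical sufficient condition, going back to Lebeau \cite{Leb}, asks that every long segment spend a fixed portion of its length well inside $U$. It fails already for a lattice of small balls. Nevertheless, (1.2) holds for all non-empty open {\em periodic} sets (T\"aufer \cite{Tau}, see also Wunsch \cite{Wun}), and for periodic sets of positive measure in the plane (Le Balc'h and Martin \cite{LM}). These results use the Floquet decomposition and the methods developed for tori \cite{Jaf,Kom,AM,BZ}. Green and Kleinhenz \cite{GK} found a comb-like dynamical condition which also covers some non-periodic sets. To our knowledge, it has remained open whether (1.2) survives when the balls of the lattice are moved arbitrarily within their cells.

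In this work we show that it does. The balls may even jump in time, and the observation may be confined to a measurable set of moments. Rescaling $(t,x)\mapsto(L^2t,Lx)$, we take $L=1$. In both theorems, $E\subset[0,1]$ is a Borel set of positive length $|E|$, $\Omega\subset E\times\R^d$ is a Borel set, and $\Omega_t=\{x:(t,x)\in\Omega\}$.

\hd{Theorem A.} {\em Suppose that $\Omega_t$ is $(r,1)$-equidistributed for each $t\in E$. Then, for every $f\in L^2(\R^d)$,}
\[
\|f\|^2\le \exp\Big(\frac{C\log(2/r)}{r^d\,|E|}\Big)\iint_\Omega|u|^2\,dx\,dt . \tag{1.3}
\]

Thus (1.2) holds for every equidistributed $U$ and every $T>0$, with $\log C_T=O(1/T)$ as $T\to0$. This order cannot be improved (subsection 5.1). The same bound follows for every non-empty open subset of a flat torus (subsection 5.2). There it was known under geometric control and for product sets such as strips (Miller \cite{Mil}). For small observation regions, the explicit constants known to us, those of Tenenbaum and Tucsnak \cite{TT} for the boundary of a rectangle, are doubly exponential in $1/T$.

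For sets with no interior, the motion replaces $\Lambda$ in the exponent of (1.1) by $\log\Lambda$.

\hd{Theorem B.} {\em Suppose that $\Omega_t$ is $(\gamma,1)$-thick for each $t\in E$. If $\widehat f$ vanishes outside the ball $\{|\xi|\le\Lambda\}$, $\Lambda\ge2$, then}
\[
\|f\|^2\le \Lambda^{C/(\gamma|E|)}\iint_\Omega|u|^2\,dx\,dt . \tag{1.4}
\]

The two theorems have a consequence for the damped Klein--Gordon equation in $\R^d$. Burq and Joly \cite{BJ} proved logarithmic decay of the energy for equidistributed damping, and Inami and Suzuki \cite{IS} extended this to thick damping. Wunsch \cite{Wun} obtained the rate $t^{-1/2}$ for periodic damping. In subsection 5.3 we get the rate $t^{-1/2}$ for all equidistributed dampings, and a polynomial rate for all thick ones. In subsection 5.4 we give a necessary and sufficient condition for observability with a uniformly continuous weight, which applies also to harmonic oscillators and constant magnetic fields.

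One local estimate in the proofs uses a norm similar to that of Bang \cite{Bang} and is adapted from Nazarov, Sodin and Volberg \cite{NSV}. Bang packs all derivatives of a function at a point into one norm, which cannot change quickly. In \cite{NSV} this leads to a Remez inequality whose exponent, the {\em Bang degree}, depends only on a priori bounds for the derivatives and on one lower bound for the function. We apply an elementary inequality of this type not to $u$, whose degree is large, but to auxiliary functions $g_p$, one for each point $p=(x,\xi)$ of the phase space. An observer who moves with velocity $2\xi$ sees, up to a phase factor, temporal frequencies of one sign only. Hence Jensen's inequality carries his observations to imaginary time, where the equation becomes the heat equation. The function $g_p$ is what he sees there. For most $p$, its degree is bounded in Theorem A, and is $O(\log\Lambda)$ in Theorem B.

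Two more ingredients are borrowed. Discarding the points where the derivatives are too large is Kovrijkine's device \cite{Kov}; Jaye and Mitkovski \cite{JM} combined it with \cite{NSV}. The use of positivity of the energy for uniqueness in time is classical, see Masuda \cite{Mas}.

\sect{\S2. The basic inequality}

Fix $a>0$. For an entire function $g$ on $\mathbb C^d$, we use the following quadratic version of Bang's norm at the origin:
\[
\N(g)^2=\sum_{\alpha\in\mathbb Z_+^d}\frac{|\partial^\alpha g(0)|^2}{a^{2|\alpha|}\,\alpha!}\,.
\]
Given $K\ge1$, put
\[
n=\lceil 41a^2+\log K+2\rceil . \tag{2.1}
\]
This number has the order of the Bang degree of a function on $[0,1]$ whose derivatives are bounded by $a^j\sqrt{j!}$ and whose maximum is $1/K$. The next two lemmas adapt Lemma 2.1 and estimate (4.1) of \cite{NSV} to this class. We include the proofs, which are short here.

\hd{Lemma 2.2.} {\em Let $\sigma\in\R^d$ be a unit vector, and $h(s)=g(s\sigma)$. Then}
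\[
|h^{(j)}(s)|\le\sqrt2\,e^{2a^2}\N(g)\,(2a^2)^{j/2}\sqrt{j!}\,,\qquad 0\le s\le1,\quad j\ge0 .
\]

\pf{Proof of the lemma} Since $\sum_{|\alpha|=j}\sigma^{2\alpha}/\alpha!=1/j!$, the Cauchy--Schwarz inequality gives
\[
|h^{(j)}(0)|=\Big|\sum_{|\alpha|=j}\frac{j!}{\alpha!}\,\sigma^\alpha\partial^\alpha g(0)\Big|\le \N(g)\,a^j\sqrt{j!}\,.
\]
We expand $h^{(j)}$ at the origin and use $(j+l)!\le2^{j+l}j!\,l!$. This yields
\[
|h^{(j)}(s)|\le\N(g)\,(2a^2)^{j/2}\sqrt{j!}\,\sum_{l\ge0}2^{-l/2}\,\frac{(2a)^l}{\sqrt{l!}}\,.
\]
By Cauchy--Schwarz again, the last sum is at most $\sqrt2\,e^{2a^2}$. \hfill$\Box$

\hd{Lemma 2.3.} {\em Suppose $g(0)=1$ and $\N(g)\le K$. Then, for $h$ as above and every compact set $S\subset[0,1]$ of positive length,}
\[
1\le\Big(\frac{2e}{|S|}\Big)^n\max_S|h| .
\]

\pf{Proof of the lemma} For $1\le j\le n$, let $s_j$ be the least $s$ with $|S\cap[0,s]|=j|S|/n$. Then $s_j\in S$ and $|s_i-s_j|\ge|i-j|\,|S|/n$. Lagrange's formula with remainder, applied to $\operatorname{Re}h$ and evaluated at the origin, gives
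\[
1\le\max_S|h|\sum_{j=1}^n\prod_{i\ne j}\frac1{|s_i-s_j|}+\frac1{n!}\max_{[0,1]}|h^{(n)}| .
\]
The sum does not exceed
\[
\Big(\frac n{|S|}\Big)^{n-1}\sum_{j=1}^n\frac1{(j-1)!\,(n-j)!}
=\Big(\frac2{|S|}\Big)^{n-1}\frac{n^n}{n!}\le\frac12\Big(\frac{2e}{|S|}\Big)^n .
\]
By (2.1), $2ea^2/n<e^{-2}$. Hence, by Lemma 2.2, the remainder is at most
\[
\sqrt2\,e^{2a^2}K\Big(\frac{2ea^2}n\Big)^{n/2}\le\sqrt2\,Ke^{2a^2-n}\le\sqrt2\,e^{-2}<\frac12\,,
\]
and the lemma follows. \hfill$\Box$

\medskip
We denote by $\B$ the unit ball in $\R^d$.

\hd{Corollary 2.4.} {\em Suppose $g(0)=1$ and $\N(g)\le K$. Then}
\[
\frac1{|\B|}\int_\B\log|g(w)|\,dw\ge-2edn .
\]

\pf{Proof of the corollary} By Lemma 2.3, the set $\{s\in[0,1]:|h(s)|\le e^{-\lambda}\}$ has length at most $2e\cdot e^{-\lambda/n}$. Integrating in $\lambda>0$, we get $\int_0^1\log^+(1/|h|)\,ds\le2en$ on every radius. In polar coordinates, the radial density of $dw/|\B|$ is $d\,s^{d-1}\le d$. \hfill$\Box$

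\medskip
Now we add the time variable. Call a function $F(w,z)$ on $\B\times\{\operatorname{Im}z\le0\}$ {\em admissible} if it is bounded and continuous, is holomorphic in $z$ for $\operatorname{Im}z<0$, and if
\[
g(w)=F(w,-i)
\]
extends to an entire function. On $\B\times\R$ consider the probability measure
\[
d\PP=\frac{dw}{|\B|}\,\frac{dt}{\pi(1+t^2)}\,.
\]

\hd{Lemma 2.5} (the basic inequality). {\em If $F$ is admissible, and $G\subset\B\times\R$ satisfies $\PP(G)\ge\theta>0$, then}
\[
|g(0)|^2\le e^{13dn/\theta}\int_G|F|^2\,d\PP+\frac1{K^2}\Big(\N(g)^2+\int|F|^2\,d\PP\Big). \tag{2.6}
\]

\pf{Proof of the lemma} We may assume that the last term in (2.6) is smaller than $|g(0)|^2$, and then that $g(0)=1$. Thus $\N(g)\le K$ and $\int|F|^2d\PP\le K^2$. Jensen's inequality for bounded analytic functions in a half-plane says that
\[
\log|g(w)|\le\int_\R\log|F(w,t)|\,\frac{dt}{\pi(1+t^2)}\,.
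\]
Together with Corollary 2.4, this gives $\int\log|F|^2d\PP\ge-4edn$. By concavity of the logarithm, the complement of $G$ contributes to this integral at most
\[
\int\log(1+|F|^2)\,d\PP\le\log(1+K^2).
\]
Hence $\int_G\log|F|^2d\PP\ge-D$, where $D=4edn+\log(1+K^2)$. Put $\vartheta=\PP(G)$ and use concavity once more, this time on $G$:
\[
\int_G|F|^2\,d\PP\ge\vartheta e^{-D/\vartheta}\ge e^{-(D+1)/\vartheta}\ge e^{-(D+1)/\theta}.
\]
It remains to note that $D+1\le4edn+2n\le13dn$. \hfill$\Box$

\medskip
Integrating (2.6) with respect to a parameter and absorbing the last term, we arrive at the form in which it will be used.

\hd{Corollary 2.7.} {\em Let admissible functions $F_p$ and sets $G_p$ with $\PP(G_p)\ge\theta$ depend measurably on a point $p$ of a $\sigma$-finite measure space. Put $g_p=F_p(\cdot,-i)$. If
\[
\int\Big(\N(g_p)^2+\int|F_p|^2\,d\PP\Big)dp\le\frac{K^2}2\int|g_p(0)|^2\,dp<\infty, \tag{2.8}
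\]
then}
\[
\int|g_p(0)|^2\,dp\le2e^{13dn/\theta}\int\!\!\int_{G_p}|F_p|^2\,d\PP\,dp .
\]

\sect{\S3. Proof of Theorem A}

We use the unitary Fourier transform, so that $\widehat u(t,\xi)=e^{-it|\xi|^2}\widehat f(\xi)$. For $p=(x,\xi)\in\R^{2d}$, put
\[
dp=(2\pi)^{-d}\,dx\,d\xi,\qquad \varphi_p(y)=\varphi_{x,\xi}(y)=e^{i\xi\cdot y}\varphi(y-x).
\]
Plancherel's theorem in $\xi$ gives
\[
\int|\langle v,\varphi_p\rangle|^2\,dp=\|v\|^2\|\varphi\|^2,\qquad v,\varphi\in L^2(\R^d). \tag{3.1}
\]

\hd{The functions $F_p$.} Let $\rho=r/2$, and let $\varphi$ be the indicator function of the ball $B(0,\rho)$ normalized by $\|\varphi\|=1$. Define
\[
F_p(w,z)=\int\widehat f(\xi+\eta)\,\overline{\widehat\varphi(\eta)}\,
e^{i(x+w)\cdot\eta-iz|\eta|^2}\,d\eta . \tag{3.2}
\]
The product of the first two factors is integrable, so $F_p$ is admissible. The Fourier transform of $\varphi_{x,\xi}$ at the point $\xi+\eta$ equals $e^{-ix\cdot\eta}\widehat\varphi(\eta)$. Expanding $|\xi+\eta|^2$, we find that, for real $t$,
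\[
F_p(w,t)=e^{it|\xi|^2}\big\langle u(t),\varphi_{x+w+2t\xi,\,\xi}\big\rangle . \tag{3.3}
\]

\hd{Verification of (2.8).} For fixed $w$ and $t$, the map $(x,\xi)\mapsto(x+w+2t\xi,\xi)$ preserves $dp$. Hence, by (3.1) and (3.3),
\[
\int\!\!\int|F_p|^2\,d\PP\,dp=\|f\|^2 .
\]
Next, we differentiate (3.2) at $w=0$, $z=-i$, apply Plancherel's theorem in $x$, and integrate in $\xi$:
\[
\int|\partial^\alpha g_p(0)|^2\,dp=\|f\|^2\int\eta^{2\alpha}e^{-2|\eta|^2}|\widehat\varphi(\eta)|^2\,d\eta .
\]
Take $a^2=\frac12$. Since $\sum_\alpha2^{|\alpha|}\eta^{2\alpha}/\alpha!=e^{2|\eta|^2}$, we obtain
\[
\int\N(g_p)^2\,dp=\|f\|^2,\qquad \int|g_p(0)|^2\,dp=\kappa\|f\|^2,
\]
where $\kappa=\int e^{-2|\eta|^2}|\widehat\varphi|^2d\eta\le1$. For $|\eta|\le1$ and $|y|\le\rho$ we have $\cos(\eta\cdot y)\ge\frac12$. So $|\widehat\varphi(\eta)|\ge c\rho^{d/2}$ for these $\eta$, and $\kappa\ge c\rho^d$. Thus (2.8) holds with $K^2=4/\kappa$, and
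\[
n\le C\log(2/r). \tag{3.4}
\]

\hd{The sets $G_p$.} Consider the Borel set
\[
\mathcal E=\{(t,y)\in E\times\R^d:\ |B(y,\rho)\setminus\Omega_t|=0\}.
\]
If $B(y_0,r)\subset\Omega_t$, then $B(y_0,\rho)\subset\mathcal E_t$. Therefore $\mathcal E_t$ is $(\rho^d,1)$-thick for each $t\in E$. Put
\[
G_p=\{(w,t)\in\B\times E:\ (t,x+w+2t\xi)\in\mathcal E\}.
\]
Whatever $p$ is, for each $t\in E$ the condition holds for at least the fraction $\rho^d$ of the points $w\in\B$. Hence
\[
\PP(G_p)\ge\theta:=\frac{\rho^d|E|}{2\pi}\,.
\]
For $(w,t)\in G_p$, the wave packet in (3.3) vanishes a.e.\ outside $\Omega_t$, so we may replace $u(t)$ there by $\mathbf 1_{\Omega_t}u(t)$. After this replacement we extend the integration to all of $\B\times E$ and apply (3.1):
\[
\int\!\!\int_{G_p}|F_p|^2\,d\PP\,dp\le\frac1\pi\int_E\|\mathbf 1_{\Omega_t}u(t)\|^2\,dt .
\]
Now Corollary 2.7 gives
\[
\|f\|^2\le\frac2{\pi\kappa}\,e^{13dn/\theta}\iint_\Omega|u|^2\,dx\,dt .
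\]
In view of (3.4) and $\kappa\ge c\rho^d$, this is (1.3). \hfill$\Box$

\sect{\S4. Proof of Theorem B}

Here there is no room for a wave packet inside $\Omega_t$, so we let the window shrink to a point. In return, we restrict $p=(x,\xi)$ to $\R^d\times B(0,2\Lambda)$. Put $V=|B(0,2\Lambda)|$ and
\[
F_p(w,z)=\int\widehat f(\xi+\eta)\,e^{i(x+w)\cdot\eta-iz|\eta|^2}\,d\eta .
\]
Since $\widehat f$ is integrable, these functions are admissible. For real $t$, the substitution $\zeta=\xi+\eta$ shows that
\[
|F_p(w,t)|=(2\pi)^{d/2}\,|u(t,x+w+2t\xi)| . \tag{4.1}
\]
Hence $\iint|F_p|^2d\PP\,dp=V\|f\|^2$. As in \S3,
\[
\int|\partial^\alpha g_p(0)|^2\,dp=\int_{|\xi|<2\Lambda}\int|\widehat f(\xi+\eta)|^2\,\eta^{2\alpha}e^{-2|\eta|^2}\,d\eta\,d\xi .
\]
With $a^2=\frac12$, summation in $\alpha$ gives $\int\N(g_p)^2dp=V\|f\|^2$. If $|\zeta|\le\Lambda$, then $B(\zeta,1)\subset B(0,2\Lambda)$. Therefore
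\[
\int|g_p(0)|^2\,dp=\int|\widehat f(\zeta)|^2\int_{|\xi|<2\Lambda}e^{-2|\zeta-\xi|^2}\,d\xi\,d\zeta\ge e^{-2}|\B|\,\|f\|^2 .
\]
Thus (2.8) holds with $K^2=4e^2(2\Lambda)^d$. The degree depends on $K$ only logarithmically, and so $n\le C\log\Lambda$.

Finally, let
\[
G_p=\{(w,t)\in\B\times E:\ (t,x+w+2t\xi)\in\Omega\}.
\]
Then $\PP(G_p)\ge\theta:=\gamma|E|/(2\pi)$. Using (4.1) and integrating first in $x$, we get
\[
\int\!\!\int_{G_p}|F_p|^2\,d\PP\,dp\le\frac V\pi\iint_\Omega|u|^2\,dx\,dt .
\]
By Corollary 2.7,
\[
\|f\|^2\le C\Lambda^d\,e^{13dn/\theta}\iint_\Omega|u|^2\,dx\,dt ,
\]
which proves (1.4). \hfill$\Box$

\sect{\S5. Variations and consequences}

In this section, constants may depend on the sets and the coefficients involved.

\hd{5.1 The order $1/T$ is sharp.} Let $U$ miss the ball $B(0,\rho)$, and take $f(x)=e^{-|x|^2/(4T)}$. Then
\[
u(t,x)=(1+it/T)^{-d/2}\exp\Big(-\frac{|x|^2}{4(T+it)}\Big),
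\]
so $|u(t,x)|^2\le e^{-|x|^2/(4T)}$ for $0\le t\le T$. Hence
\[
\int_0^T\!\!\int_U|u|^2\le T e^{-\rho^2/(8T)}(8\pi T)^{d/2}=2^d\,Te^{-\rho^2/(8T)}\|f\|^2 .
\]
On compact manifolds, a lower bound for the constant of the same order is due to Miller \cite{Mil}.

\hd{5.2 Flat tori.} Let $\mathbb T=\R^d/\Gamma$, where $\Gamma$ is any lattice.

\hd{Corollary 5.2.1.} {\em For each non-empty open set $U\subset\mathbb T$ there is $C$ such that, for all Borel sets $E\subset[0,1]$ of positive length and all $f\in L^2(\mathbb T)$,}
\[
\int_{\mathbb T}|f|^2\le e^{C/|E|}\int_E\int_U|e^{it\Delta}f|^2 .
\]

\pf{Proof of the corollary} The lift of $U$ to $\R^d$ is $(r,L)$-equidistributed with some $L\ge1$. It suffices to consider trigonometric polynomials $f$. Let $u$ be the corresponding periodic solution. Take a Schwartz function $\chi$ with $\|\chi\|=1$, and apply the rescaled Theorem A to $f_\varepsilon(x)=\varepsilon^{d/2}\chi(\varepsilon x)f(x)$. The solution with the initial value $\chi(\varepsilon x)e^{ik\cdot x}$ is
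\[
e^{ik\cdot x-it|k|^2}\,(e^{it\varepsilon^2\Delta}\chi)(\varepsilon x-2\varepsilon tk).
\]
Therefore $\|e^{it\Delta}f_\varepsilon-\varepsilon^{d/2}\chi(\varepsilon\,\cdot)u(t)\|\to0$ as $\varepsilon\to0$, uniformly in $t\in[0,1]$. The integral of a bounded periodic function against $\varepsilon^d|\chi(\varepsilon x)|^2dx$ tends to its mean value. Passing to the limit, we get the result. \hfill$\Box$

\hd{5.3 Damped waves.} Let $b\in L^\infty(\R^d)$, $b\ge0$. The equation
\[
\partial_t^2v-\Delta v+v+b\,\partial_tv=0
\]
defines a contraction semigroup on $\mathcal H=H^1\times L^2$. Its generator is $A(v_0,v_1)=(v_1,\Delta v_0-v_0-bv_1)$, with the domain $H^2\times H^1$. Let $m(t)$ be the norm of $e^{tA}$ as an operator from this domain to $\mathcal H$.

\hd{Corollary 5.3.1.} {\em The following conditions are equivalent:

{\rm(i)} $m(t)\to0$ as $t\to\infty$;

{\rm(ii)} the set $U=\{b\ge\varepsilon\}$ is thick for some $\varepsilon>0$;

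{\rm(iii)} $m(t)=O(t^{-\beta})$ for some $\beta>0$.

\noindent If $U$ is equidistributed, then {\rm(iii)} holds with $\beta=\frac12$.}

\medskip
The equivalence of (i) and (ii) is in \cite{IS}. The passage from observability to decay is standard, cf.\ \cite{AL,Wun}. It relies on the theorem of Borichev and Tomilov \cite{BT}: {\em if $A$ generates a bounded $C_0$-semigroup on a Hilbert space, has no spectrum on $i\R$, and $\|(i\lambda-A)^{-1}\|=O(|\lambda|^q)$ as $\lambda\to\pm\infty$, with $q>0$, then $\|e^{tA}A^{-1}\|=O(t^{-1/q})$.}

\pf{Proof of the corollary} Clearly, (iii) implies (i). If (ii) fails, then suitable translates of $b$ tend to zero in measure on bounded sets. By Duhamel's formula, the corresponding solutions with fixed initial data converge, at each time, to the undamped solution. The energy of the latter is constant, so (i) fails.

Assume (ii). We claim that for some $k\ge0$, all $\mu\in\R$ and all $v\in H^2$,
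\[
\|v\|\le C(1+|\mu|)^{k/2}\big(\|v\|_{L^2(U)}+\|(\Delta+\mu)v\|\big), \tag{5.3.2}
\]
with $k=0$ if $U$ is equidistributed. Indeed, let $f$ be the part of $v$ with frequencies $|\xi|\le2\sqrt{1+|\mu|}$. Then
\[
\|v-f\|\le\|(\Delta+\mu)v\|,\qquad \|e^{it\Delta}f-e^{-it\mu}f\|\le|t|\,\|(\Delta+\mu)v\|,
\]
and we apply to $f$ the rescaled Theorem B or Theorem A.

For real $\lambda$, put $P_\lambda=-\Delta+1-\lambda^2+i\lambda b$ and $h=P_\lambda v$. The imaginary and real parts of $\langle h,v\rangle$ give
\[
|\lambda|\int b|v|^2\le\|h\|\,\|v\|,\qquad \|v\|_{H^1}^2\le\lambda^2\|v\|^2+\|h\|\,\|v\| . \tag{5.3.3}
\]
If $|\lambda|\le\frac12$, the second bound yields $\|v\|\le C\|h\|$. If $|\lambda|\ge\frac12$, the first one and (5.3.2) with $\mu=\lambda^2-1$ yield
\[
\|v\|\le C|\lambda|^k\Big(\|h\|+\big(|\lambda|\,\|h\|\,\|v\|\big)^{1/2}\Big),
\]
whence $\|v\|\le C|\lambda|^{2k+1}\|h\|$. Since $P_\lambda^*=P_{-\lambda}$, the inverse $R_\lambda=P_\lambda^{-1}$ exists for all real $\lambda$.

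The equation $(i\lambda-A)(v_0,v_1)=(h_0,h_1)$ is solved uniquely by
\[
v_0=R_\lambda\big(h_1+(b+i\lambda)h_0\big),\qquad v_1=i\lambda v_0-h_0 .
\]
So $A$ has no spectrum on $i\R$. Let $|\lambda|\ge1$. By (5.3.3) and duality, the norms of $R_\lambda:L^2\to H^1$ and $R_\lambda:H^{-1}\to L^2$ are $O(|\lambda|^{2k+2})$. The identity
\[
\lambda^2R_\lambda h_0=-h_0+R_\lambda(1-\Delta+i\lambda b)h_0
\]
now shows that $\|R_\lambda h_0\|\le C|\lambda|^{2k}\|h_0\|_{H^1}$. Hence $\|v_0\|\le C|\lambda|^{2k+1}\|(h_0,h_1)\|_{\mathcal H}$. Using (5.3.3) once more, we get $\|(i\lambda-A)^{-1}\|\le C|\lambda|^{2k+2}$. Thus (iii) holds with $\beta=1/(2k+2)$. \hfill$\Box$

\hd{5.4 Oscillators and magnetic fields.} Let $M$ be a real $d\times d$ matrix, let $Q\ge0$ be a quadratic form on $\R^d$, and let
\[
H=(-i\nabla-Mx)^2+Q(x)\ge0 .
\]
Denote by $\Phi_t$ the Hamiltonian flow of $|\xi-Mx|^2+Q(x)$. It is linear and preserves volume. Let $x_t(p)$ be the position component of $\Phi_tp$, and let $W(p)$ be the unitary operator $\varphi\mapsto\varphi_p$. We use two standard facts. First, up to constant factors of modulus one,
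\[
W(p)W(p')=W(p+p'),\qquad e^{-itH}W(p)e^{itH}=W(\Phi_tp), \tag{5.4.1}
\]
see \cite[Chapters 1 and 4]{Fol}. Second, $|e^{-H}\varphi|\le e^{\Delta}|\varphi|$ pointwise, by the diamagnetic inequality \cite{AHS}.

\hd{Theorem 5.4.2.} {\em Let $b\ge0$ be a bounded Borel function on $[0,T]\times\R^d$, and let the functions $b(t,\cdot)$ have a common modulus of continuity. The estimate
\[
\|f\|^2\le C\int_0^T\!\!\int b\,|e^{-itH}f|^2\,dx\,dt,\qquad f\in L^2(\R^d), \tag{5.4.3}
\]
holds if and only if, for some $L>0$,}
\[
\inf_{p\in\R^{2d}}\int_0^T\!\!\int_{|y|<L}b\big(t,x_t(p)+y\big)\,dy\,dt>0 . \tag{5.4.4}
\]

So the trajectories need not meet the support of $b$; it is enough that they pass at a bounded distance from it. For $H=-\Delta$ and $b=b(x)$, condition (5.4.4) says that $\{b\ge\varepsilon\}$ is thick for some $\varepsilon>0$. For confining subquadratic potentials, Prouff \cite{Pro} proved a criterion of this kind up to an enlargement of the observation set. For the operators considered here, no enlargement is needed.

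\pf{Proof of the theorem} Assume (5.4.3). Fix $\varphi$ with $\|\varphi\|=1$, and put $v_t=e^{-itH}\varphi$. By (5.4.1), $|e^{-itH}\varphi_p|$ is the translate of $|v_t|$ by $x_t(p)$. The set $\{v_t:0\le t\le T\}$ is compact in $L^2$. Hence, given $\delta>0$, there is $L$ such that
\[
\int\big(|v_t|^2-L\,\mathbf 1_{B(0,L)}\big)^+\le\delta,\qquad 0\le t\le T .
\]
Taking $f=\varphi_p$ and $\delta$ small, we obtain (5.4.4).

Conversely, assume (5.4.4). For a small $\varepsilon>0$, the measure of the set
\[
\{(t,y)\in[0,T]\times B(0,L):\ b(t,x_t(p)+y)\ge2\varepsilon\} \tag{5.4.5}
\]
is bounded from below uniformly in $p$. Write $x_t(0,\eta)=S_t\eta$. The function $\det S_t$ is analytic and is asymptotic to $(2t)^d$ at the origin, so it has finitely many zeros on $[0,T]$. We remove a neighbourhood of these zeros, so small that the measure of (5.4.5) stays uniformly bounded from below. For the remaining $t$ and a large fixed $R$, the maps $w\mapsto RS_tw$ have bounded Jacobians and send $\B$ onto sets containing $B(0,L)$. Therefore the sets
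\[
G_p=\{(w,t)\in\B\times[0,T]:\ b\big(t,x_t(p)+RS_tw\big)\ge2\varepsilon\}
\]
satisfy $\PP(G_p)\ge\theta>0$ for all $p$.

Choose $\rho$ such that $|b(t,x)-b(t,x')|\le\varepsilon$ whenever $|x-x'|\le\rho$. Let $\varphi$ be the normalized indicator function of $B(0,\rho)$, and let $\psi=e^{-H}\varphi$. Then $\psi\ne0$ and $|\psi(y)|\le Ce^{-|y|^2/8}$. Put
\[
F_p(w,z)=\big\langle e^{-izH}W(0,Rw)^*W(p)^*f,\varphi\big\rangle .
\]
We have $g_p(w)=\int(W(p)^*f)(y)\,\overline{\psi(y)}\,e^{-iRw\cdot y}\,dy$. Since also $H\ge0$, the functions $F_p$ are admissible. By (3.1), with $a=3R$,
\[
\int|g_p(0)|^2\,dp=\|\psi\|^2\|f\|^2,\qquad
\int\N(g_p)^2\,dp=\|f\|^2\int e^{|y|^2/9}|\psi|^2\,dy<\infty .
\]
For real $t$, (5.4.1) gives
\[
|F_p(w,t)|=|\langle e^{-itH}f,\varphi_{p'}\rangle|,\qquad p'=\Phi_t\big(p+(0,Rw)\big),
\]
and the map $p\mapsto p'$ preserves $dp$. Hence $\iint|F_p|^2d\PP\,dp=\|f\|^2$, and (2.8) holds with $K$ independent of $f$. For $(w,t)\in G_p$, the packet $\varphi_{p'}$ is supported where $b(t,\cdot)\ge\varepsilon$. As in \S3, Corollary 2.7 and (3.1) now bound $\|f\|^2$ by a constant times the integral of $|e^{-itH}f|^2$ over $\{b\ge\varepsilon\}$. This proves (5.4.3). \hfill$\Box$

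\hd{5.5 Sets without interior.} We do not know whether the power of $\Lambda$ in Theorem B can be replaced by a constant when $d\ge2$. Thus (1.2) for arbitrary measurable thick sets is not settled here. By the argument of subsection 5.2, it would imply observability from all sets of positive measure on tori of every dimension; see Burq and Zhu \cite{BZh} for a discussion of that problem.

\end{document}
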